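\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Co}{\mathbb C}
\newcommand{\Ro}{\mathbb R}
\newcommand{\Zo}{\mathbb Z}
\newcommand{\Po}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}

\title{Counterexamples to the Levi Problem for Weakly Pseudoconvex Domains in K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We construct pseudoconvex domains with real analytic boundary in projective manifolds that have no pseudoconvex exhaustion. We also show that Siu's conjecture on holomorphic functions on weakly pseudoconvex domains fails for $L^2$ functions, even if the boundary is real analytic and strictly pseudoconvex off one compact curve. If the boundary may have singular points, it fails for all holomorphic functions.
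\end{abstract}

\section{Introduction.}
Let $D$ be a relatively compact domain with smooth boundary $bD$ in a complex manifold $M$. If $bD$ is strictly pseudoconvex, then $D$ has a plurisubharmonic exhaustion function and, by Grauert's solution of the Levi problem [G1], is holomorphically convex. Gromov, Henkin and Shubin [GHS] proved that every regular covering of such a domain carries an infinite-dimensional space of holomorphic $L^2$ functions. Brudnyi extended this to arbitrary coverings [Br2], and proved Hartogs type theorems for $CR$-functions of controlled growth on coverings [Br1], [Br3]. These results use strict pseudoconvexity of the whole boundary, or a Stein or strictly pseudoconvex ambient manifold. Grauert's examples [G3] show that a weakly pseudoconvex domain in a projective manifold need not be holomorphically convex. They leave open two basic questions about what remains of the theory.

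\medskip\noindent
{\bf Question A.} {\em If $M$ is K\"ahler and $bD$ is smooth and pseudoconvex, does $D$ have a plurisubharmonic exhaustion function?}
\medskip

Grauert's examples have one. Diederich and Forn\ae ss [DF] found a smoothly bounded pseudoconvex domain without pseudoconvex exhaustion in a non-K\"ahler manifold. The K\"ahler question goes back to Diederich and Ohsawa [DO2], who answered it positively for disc bundles over compact K\"ahler manifolds. See Seo [Se] for bundles with other symmetric fibres.

\medskip\noindent
{\bf Question B.} {\em If $bD$ is pseudoconvex, and strictly pseudoconvex at a point $P$, is there a holomorphic function on $D$ that is unbounded near $P$?}
\medskip

A positive answer was conjectured by Siu [S2] as the noncompact counterpart of the Grauert--Riemenschneider conjecture. The latter, proved in [S1], [S2], [D], corresponds to the unit disc bundle of a seminegative line bundle. For surfaces with connected real analytic $bD$ the answer is positive, since $D$ is then holomorphically convex [DO1]. In the presence of a transversal circle action, Morse inequalities give many $CR$-functions on $bD$ and many holomorphic functions smooth up to $bD$, see [HLi], [HHLS]. This suggests that one strictly pseudoconvex point should be enough for the $L^2$ theory of [GHS].

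We answer Question A negatively, disprove the $L^2$ and $CR$ forms of Siu's conjecture, and disprove the conjecture for pseudoconvex boundaries that are not everywhere smooth. To state the results we fix some terminology. An open set $G\subset M$ is {\em locally Stein} if each point of $M$ has a neighbourhood whose intersection with $G$ is Stein or empty. For smooth boundaries this is the same as pseudoconvexity. Let $\delta$ be the distance to $bD$ in a Hermitian metric on $M$. A function $F$ on $D$ has {\em polynomial growth} if $|F|\le C\delta^{-N}$ for some $C,N$. By the submean inequality, every holomorphic function in $L^p(D)$, $0<p\le\infty$, has polynomial growth. On coverings we use the pullback of the metric.

\begin{Th}\label{te1}
For every $n\ge3$ there are a projective manifold $M$ of dimension $n$, a domain $D\subset M$ and a compact set $K\subset D$ such that
\begin{itemize}
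\item[(a)] $bD$ is smooth, real analytic, connected and pseudoconvex, and it is strictly pseudoconvex outside a complex hypersurface of $M$;
\item[(b)] no locally Stein open set containing $K$ is relatively compact in $D$.
\end{itemize}
In particular, $D$ has no plurisubharmonic exhaustion function.
\end{Th}

By the theorem of [DO1] quoted above, this statement is false for $n=2$.

\begin{Th}\label{te2}
For every $n\ge2$ there is a Stein domain $D$ with smooth connected real analytic boundary in a projective manifold of dimension $n$ such that
\begin{itemize}
\item[(a)] $bD$ is strictly pseudoconvex outside one compact complex curve;
\item[(b)] every holomorphic function of polynomial growth on $D$ is constant;
\item[(c)] $D$ has a regular covering with group $\Zo^4$ on which every holomorphic $L^2$ function is zero.
\end{itemize}
\end{Th}

A compact strictly pseudoconvex $CR$-manifold of dimension at least five is embedded by its $CR$-functions [BM]. Degeneracy of the Levi form along a single curve can destroy all of these functions.

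\begin{Cor}\label{c1}
If $n\ge3$, every continuous $CR$-function on the boundary of the domain of Theorem \ref{te2} is constant.
\end{Cor}

In the last theorem there is no growth condition.

\begin{Th}\label{te3}
There are a three-dimensional K\"ahler manifold $M$, a complex hypersurface $H\subset M$ and a locally Stein domain $D\subset\subset M$ such that
\begin{itemize}
\item[(a)] $bD\setminus H$ is a smooth real analytic hypersurface whose strictly pseudoconvex points are dense in $bD$;
\item[(b)] $D$ carries a bounded real analytic plurisubharmonic function that is strictly plurisubharmonic outside a complex hypersurface;
\item[(c)] every holomorphic function on $D$ is constant.
\end{itemize}
\end{Th}

\begin{Rem}\label{re1}
{\rm (A) We do not settle Question B when $bD$ is everywhere smooth and the function may grow arbitrarily fast. Theorems \ref{te2} and \ref{te3} show that a positive answer needs some regularity of $bD$, and functions of more than polynomial growth.

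(B) Several ingredients are borrowed. Flat half-plane bundles with dilations as holonomy occur in [DF] and [O]. Infinite chains of compact curves are a known obstruction to holomorphic convexity of coverings, see [N]. The vanishing in Theorems \ref{te2} and \ref{te3} is modelled on Myrberg's Riemann surface of infinite genus [M], and the Laplace transform in Lemma \ref{le5} is the usual tool for periodic ends. Placing a product of a given manifold with an auxiliary factor inside a better space is also a device of Kusakabe and Ohsawa [KO], who recently gave a counterexample to the Levi problem in singular Stein spaces.}
\end{Rem}

\section{Proofs.}
{\bf 2.1. Ball bundles.} The first two theorems use the same construction. Let $\widetilde Y\to Y$ be a regular covering of a complex manifold with group $\Gamma$. Let $\chi:\Gamma\to\Ro_+$ and $u:\Gamma\to U(1)$ be characters, and let $l\ge0$. We write points of $\Po^{l+1}$ as $[a:X:b]$ with $X\in\Co^l$, and let $\Gamma$ act on $\widetilde Y\times\Po^{l+1}$ by
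\begin{equation}\label{eq1}
\gamma(y,[a:X:b])=\bigl(\gamma y,[\chi(\gamma)a:\chi(\gamma)^{1/2}u(\gamma)X:b]\bigr).
\end{equation}
The quotient is the projectivization of a flat vector bundle on $Y$. Suppose that $\phi_+,\phi_-\ge0$ are real analytic functions on $\widetilde Y$ with $\phi_\pm\circ\gamma=\chi(\gamma)^{\pm1}\phi_\pm$. Then $\gamma$ multiplies the Hermitian form
\begin{equation}\label{eq2}
Q:=|X|^2+\phi_+(y)|b|^2+\phi_-(y)|a|^2-\re(a\bar b)
\end{equation}
by $\chi(\gamma)$, so $\{Q<0\}$ is a well-defined open subset of the quotient. Its fibre over $y$ is projectively equivalent to a ball if $4\phi_+\phi_-<1$, and is empty otherwise. The fibre of $\{Q=0\}$ is a sphere, a point or empty according as $4\phi_+\phi_-$ is less than, equal to or greater than $1$. The charts $\{a=1\}$ and $\{b=1\}$ cover $\{Q\le0\}$. In the chart $\{b=1\}$ we write $\sigma$ for $a$.

\medskip\noindent
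{\bf 2.2. Proof of Theorem \ref{te1}.} Take a plane nodal cubic, viewed as $\Po^1$ with $0$ and $\infty$ identified. Blow up ten distinct smooth points $p_1,\dots,p_{10}$ of it, where $p_1=2$ and $p_2=1$. Let $S$ be the resulting surface, $E_i$ the exceptional curves and $C$ the strict transform of the cubic. Then $C^2=-1$, so by [G2] there is a contraction $\pi:S\to S_0$ of $C$ to a point $o$ of a normal complex surface. Let $U$ be the preimage of a small ball about $o$ in a local embedding of $S_0$. Then $\pi(U)$ is Stein and the inclusion $C\subset U$ is a homotopy equivalence. In particular $\pi_1(U)=\Zo$.

Put $L:=\Oo_S(E_1-E_2)$. The function $(z-2)/(z-1)$ takes the values $2$ at $0$ and $1$ at $\infty$. Hence $L|_C$ is the flat line bundle with holonomy $2$ along a suitable generator $\tau$ of $\pi_1(C)$.

\begin{Lm}\label{le1}
$L|_U$ is isomorphic to the flat line bundle on $U$ with holonomy $2$ along $\tau$.
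\end{Lm}
{\bf Proof.} It suffices to show that a holomorphic line bundle on $U$ which is trivial on $C$ is trivial. The dualizing sheaf of $C$ is trivial and $\Oo_C(-jC)$ has degree $j$, so $H^1(C,\Oo_C(-jC))=0$ for $j\ge1$. The theorem on formal functions gives $R^1\pi_*\Oo(-C)=0$, whence $H^1(U,\Oo(-C))=0$. Thus $H^1(U,\Oo)\to H^1(C,\Oo_C)$ is injective.

We now use the exponential sequences and the equalities $H^i(U,\Zo)=H^i(C,\Zo)$. A line bundle trivial on $C$ has zero Chern class, so it comes from a class $\alpha\in H^1(U,\Oo)$. The restriction $\alpha|_C$ is integral. After subtracting an integral class we have $\alpha|_C=0$, and therefore $\alpha=0$. \ \ $\Box$

\medskip
Let $\widetilde U$ be the universal covering of $U$ and $\widetilde C$ the preimage of $C$. The sheaves $\pi_*(L^{\pm1}\otimes\Oo(-C))$ are coherent. Taking generators near $o$ and shrinking $U$, we get holomorphic maps $f,g:\widetilde U\to\Co^k$ whose zero sets equal $\widetilde C$ and which satisfy
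$$
f\circ\tau=2f,\qquad g\circ\tau=g/2 .
$$
Adjoin to $f$ the products of its components with the coordinates of the local embedding of $S_0$. Then $f$ is an immersion on $\widetilde U\setminus\widetilde C$.

The function $\psi:=4|f|^2|g|^2$ descends to $U$ and vanishes exactly on $C$. Multiplying $f$ by a suitable large constant, we may assume by Sard's theorem that $1$ is a regular value of $\psi$, and that the component $B$ of $\{\psi<1\}$ containing $C$ is relatively compact in $U$. Then $\overline B$ is a connected component of $\{\psi\le1\}$.

Apply Section 2.1 with
$$
Y=U,\quad l=n-3,\quad \chi(\tau)=4,\quad u=1,\quad \phi_+=|f|^2,\quad \phi_-=|g|^2 .
$$
By Lemma \ref{le1} the quotient is an open subset of the bundle $M$ of lines in $L^2\oplus L^{\oplus l}\oplus\Oo_S$ over $S$. This is a projective manifold of dimension $n$. Let $D$ be the part of $\{Q<0\}$ over $B$. It is connected, since $B$ and the fibres are.

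We check (a). In the chart $\{b=1\}$ the domain is defined by the real analytic plurisubharmonic function
$$
\rho=|X|^2+|f|^2+|\sigma g|^2-\re\sigma .
$$
The differential of $\rho$ along the fibres vanishes only on the real analytic section $X=0$, $\sigma=1/(2|g|^2)$ over $U\setminus C$. On this section $\rho=(\psi-1)/(4|g|^2)$. Since $1$ is a regular value of $\psi$, we have $d\rho\ne0$ wherever $\rho=0$. Over $U\setminus C$ the map $(y,\sigma,X)\mapsto(X,f,\sigma g)$ is an immersion, so $\rho$ is strictly plurisubharmonic there. The chart $\{a=1\}$ is treated in the same way, with the function $|X|^2+|bf|^2+|g|^2-\re b$.

Hence $bD$ is the part of $\{Q=0\}$ over $\overline B$. It is smooth, real analytic and pseudoconvex, and strictly pseudoconvex off the preimage of $C$. It is connected, because it is compact and maps onto $\overline B$ with connected fibres.

We check (b). The curve $\widetilde C$ is an infinite chain of rational curves. Let $C_0\cong\Po^1$ be one of them, with nodes $o_0$ and $o_1=\tau o_0$, and let $\Pi=\{\re\sigma>0\}$. Since $f=g=0$ on $C_0$, the points $(y,[\sigma:0:1])$ define a holomorphic map $j:C_0\times\Pi\to D$. By (\ref{eq1}),
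\begin{equation}\label{eq3}
j(o_1,4\sigma)=j(o_0,\sigma).
\end{equation}
Put $K:=j(C_0\times[1,4])$. Let $G\supset K$ be a locally Stein open subset of $D$, and let $G':=j^{-1}(G)$. This is a locally Stein open subset of $C_0\times\Pi$. We claim that it contains $C_0\times[1,\infty)$.

If not, there is a least $\sigma_1>4$ with $C_0\times\{\sigma_1\}\not\subset G'$. By (\ref{eq3}) and the minimality of $\sigma_1$, we have $(o_1,\sigma_1)\in G'$. Choose an affine coordinate $z$ on $C_0$ that vanishes at $o_1$. The set $G'\cap(\Co\times\Pi)$ is pseudoconvex, so the Hartogs radius
$$
R(\sigma):=\sup\{r:\ \{|z|<r\}\times\{\sigma\}\subset G'\}
$$
has the property that $-\log R$ is subharmonic or identically $-\infty$ on a small disc about $\sigma_1$. But $R=\infty$ on a neighbourhood of each point of $(1,\sigma_1)$. Hence $R(\sigma_1)=\infty$. The pole of $z$ can be any point other than $o_1$, so $C_0\times\{\sigma_1\}\subset G'$. This contradiction proves the claim.

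As $\sigma\to+\infty$, the point $j(o_0,\sigma)\in G$ tends to the image of $(o_0,[1:0:0])$, which lies in $bD$. This proves (b). Finally, the sublevel sets of a plurisubharmonic exhaustion function would be locally Stein and relatively compact in $D$, and one of them would contain $K$. \ \ $\Box$

\medskip\noindent
{\bf 2.3. Proof of Theorem \ref{te2}.} Let $E$ be a compact Riemann surface of genus two, with a fixed Hermitian metric and universal covering $\widetilde E$. Let $V\cong\Co^2$ be the space of antiholomorphic $1$-forms on $E$, with the $L^2$ norm $|\cdot|$. For $\beta\in V$ define
$$
e_\beta(x):=\exp\int_{x_0}^x(\beta-\bar\beta),\quad x\in\widetilde E,\qquad L_\beta:=\bar\partial-\beta .
$$
Then $|e_\beta|=1$, $L_\beta e_\beta=0$, and $e_\beta\circ\gamma=u_\beta(\gamma)e_\beta$ for a unitary character $u_\beta$ of $\pi_1(E)$. By Hodge theory, $\beta\mapsto u_\beta$ maps $V$ onto the group of unitary characters, and its kernel $\Lambda$ is a lattice of rank four. We regard $L_\beta$ as an operator from the Sobolev space $H^1(E)$ to $L^2$ forms of type $(0,1)$. It is elliptic and so has closed range.

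If $L_\beta w=0$ on $E$, then $w/e_\beta$ is holomorphic on $\widetilde E$ and its modulus attains a maximum, so it is constant. Thus the kernel of $L_\beta$ is zero for $\beta\notin\Lambda$, and consists of the constants for $\beta=0$.

\begin{Lm}\label{le2}
There is a constant $C$ such that for all $\beta\in V$ and $w\in H^1(E)$
$$
\dist(\beta,\Lambda)\,\|w\|_{L^2}\le C\|L_\beta w\|_{L^2}.
$$
\end{Lm}
{\bf Proof.} For $\lambda\in\Lambda$ the function $e_\lambda$ descends to $E$, and $L_{\beta+\lambda}(e_\lambda w)=e_\lambda L_\beta w$. So we may assume that $|\beta|=\dist(\beta,\Lambda)$; such $\beta$ form a compact set. If the estimate fails, there are such $\beta_j\neq0$ and functions $w_j$ with $\|w_j\|_{L^2}=1$ and $\|L_{\beta_j}w_j\|_{L^2}=o(|\beta_j|)$. The $w_j$ are bounded in $H^1$. Passing to a subsequence, we have $w_j\to w$ in $L^2$, $\beta_j\to\beta$ and $\beta_j/|\beta_j|\to\beta'$. Then $L_\beta w=0$ and $w\ne0$, so $\beta=0$ and $w$ is constant. The form $\beta'$ is orthogonal to the range of $\bar\partial$. Hence
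$$
0=\lim_j\,|\beta_j|^{-1}(L_{\beta_j}w_j,\beta')=-(w\beta',\beta')=-w ,
$$
a contradiction. \ \ $\Box$

\medskip
Given $\theta\in V\setminus\{0\}$, call $\beta\in V$ {\em admissible} if for some $c>0$
\begin{equation}\label{eq4}
\dist(k\theta+\beta,\Lambda)\ge c\,|k|\,(1+|k|)^{-4}\quad\mbox{for all}\quad k\in\Co .
\end{equation}

\begin{Lm}\label{le3}
There is $\theta$ for which $0$ and almost every $\beta\in V$ are admissible.
\end{Lm}
{\bf Proof.} For $\lambda\in\Lambda\setminus\{0\}$, the set of unit vectors $\theta$ with $\dist(\lambda,\Co\theta)<|\lambda|^{-2}$ has measure $O(|\lambda|^{-6})$. These measures have a finite sum. By the Borel--Cantelli lemma there is a unit vector $\theta$ with $\dist(\lambda,\Co\theta)\ge c|\lambda|^{-2}$ for all $\lambda\in\Lambda\setminus\{0\}$.

Fix this $\theta$. In any bounded subset of $V$, the set of $\beta$ with $\dist(\lambda-\beta,\Co\theta)<(1+|\lambda|)^{-3}$ has measure $O((1+|\lambda|)^{-6})$. So for almost every $\beta$ we have $\dist(\lambda-\beta,\Co\theta)\ge c_\beta(1+|\lambda|)^{-3}$ for all $\lambda\in\Lambda$.

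A lattice point nearest to $k\theta+\beta$ has norm $O(1+|k|)$. This gives (\ref{eq4}) in both cases, because $|k\theta|=|k|$ when $\beta=0$ and the nearest point is $0$. \ \ $\Box$

\medskip
Fix $\theta$ as in the lemma. Fix also $\zeta\in V$ such that $m\zeta$ is admissible and not in $\Lambda$ for every integer $m\ge1$; almost every $\zeta$ has this property. Put
$$
h(x):=\int_{x_0}^x(\theta+\bar\theta),\qquad \chi(\gamma):=e^{h\circ\gamma-h}.
$$
The function $h$ is harmonic and $\bar\partial h=\theta$, so $e^h$ is strictly subharmonic off the zeros of $\theta$. Choose a real analytic function $v$ on $E$ that is strictly subharmonic at these zeros. At such a zero $dd^c(e^hv)=e^hdd^cv>0$. Hence for small $\epsilon>0$ the function $\phi:=e^h(1+\epsilon v)$ is positive and strictly subharmonic on $\widetilde E$.

Apply Section 2.1 with
$$
Y=E,\quad l=n-2,\quad u=u_\zeta,\quad \phi_+=\phi,\quad \phi_-=0 .
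$$
The quotient $M$ is a projective manifold of dimension $n$. The domain $D:=\{Q<0\}$ is a ball bundle over $E$, with universal covering
$$
\widetilde D=\{(x,\sigma,X)\in\widetilde E\times\Co\times\Co^{l}:\ \re\sigma>\phi(x)+|X|^2\}.
$$

\begin{Lm}\label{le4}
$D$ is Stein, $bD$ is smooth, connected and real analytic, and (a) holds.
\end{Lm}
{\bf Proof.} The chart $\{a=1\}$ contains $\overline D$. The function $r:=-e^hQ/|a|^2$ is invariant under (\ref{eq1}), and its differential along the fibres does not vanish on $\{r=0\}$. So $bD$ is a real analytic sphere bundle over $E$, and $r$ is comparable with $\delta$ on $D$.

The part of $bD$ outside the chart $\{b=1\}$ is the compact curve $E\times\{[1:0:0]\}$. In that chart the Levi form of $\phi+|X|^2-\re\sigma$ is nonnegative. Its kernel is spanned by $\partial/\partial\sigma$, which is not a complex tangent vector of any level set. This proves (a). It also shows that
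$$
-\log r=-\log(\re\sigma-\phi-|X|^2)+2\log|\sigma|-h
$$
is strictly plurisubharmonic on $D$. This function is an exhaustion, so $D$ is Stein. \ \ $\Box$

\medskip
The next lemma is a Liouville theorem on the Levi-flat hypersurface $\{\sigma>0,\ X=0\}$ of the surface $\{X=0\}$.

\begin{Lm}\label{le5}
Let $\beta$ be admissible, with $\beta=0$ or $\beta\notin\Lambda$. Let $w$ be a smooth function on $E\times[t_0,\infty)$ such that
\begin{equation}\label{eq5}
\bar\partial_xw=\theta\,\partial_tw+\beta w,\qquad |w(x,t)|\le Ce^{Nt},
\end{equation}
where $N\ge0$. Then $w$ is constant if $\beta=0$, and $w=0$ otherwise.
\end{Lm}
{\bf Proof.} Let $\vartheta(t)$ be a smooth function equal to $0$ near $t_0$ and to $1$ for $t\ge t_0+1$. Set
$$
W(k):=\int\vartheta\, w\,e^{-kt}dt\quad(\re k>N),\qquad P(k):=-\theta\int\vartheta' w\,e^{-kt}dt .
$$
The function $P$ is entire with values in $L^2$ forms. It decreases faster than any power of $|k|$ in each vertical strip. Write $T(k):=L_{k\theta+\beta}$. Integration by parts in (\ref{eq5}) gives
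\begin{equation}\label{eq6}
T(k)W(k)=P(k)\qquad(\re k>N)
\end{equation}
in the sense of distributions, and so $W(k)\in H^1(E)$.

We continue $W$ analytically. For $k\neq0$ the operator $T(k)$ is injective, by (\ref{eq4}), and has closed range. If $A$ is a bounded left inverse of $T(k_0)$, then $A(k):=(AT(k))^{-1}A$ is a holomorphic left inverse of $T(k)$ near $k_0$. Near $k_0$, the set of $k$ for which $P(k)$ lies in the range of $T(k)$ is the zero set of the holomorphic map $(T(k)A(k)-1)P(k)$. This set contains the half-plane $\re k>N$, and $\Co\setminus\{0\}$ is connected. So (\ref{eq6}) has a unique solution $W(k)$ for every $k\ne0$, and this solution is holomorphic in $k$. By Lemma \ref{le2} and (\ref{eq4}),
$$
\|W(k)\|_{L^2}\le C|k|^{-1}(1+|k|)^4\|P(k)\|_{L^2}.
$$
Thus $W$ decreases rapidly in vertical strips and has at most a simple pole at $0$. The residue $w_0$ satisfies $L_\beta w_0=\lim_{k\to0}kP(k)=0$. So $w_0$ is a constant, and it is zero if $\beta\ne0$.

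The function $w_1:=w-w_0$ satisfies the same equation as $w$. Moving the contour in the Laplace inversion formula gives, for every $p>0$ and $t\ge t_0+1$,
$$
w_1(\cdot,t)=\frac1{2\pi i}\int_{\re k=-p}W(k)e^{kt}\,dk .
$$
Hence every $t$-derivative of $w_1$ has $L^2(E)$ norm $O(e^{-pt})$. Applying the elliptic estimate for $\bar\partial$ twice to the equation, we get the same bound for $w_1$ in $H^2(E)$. Therefore
$$
\max_E|w_1(\cdot,t)|=O(e^{-pt})\quad\mbox{for every}\quad p>0 .
$$

It remains to show that $w_1=0$. Suppose not. For $p>0$ the function $e^{pt}|w_1|$ tends to zero as $t\to\infty$, so it attains a positive maximum. Among the maximum points choose one with the least $t$. The manifold $E\times(t_0,\infty)$ is foliated by the Riemann surfaces $t+h(x)={\rm const}$. By (\ref{eq5}), $w_1/e_\beta$ is holomorphic along them, while $t$ is a nonconstant harmonic function on each. If the chosen point had $t>t_0$, the subharmonic function $e^{pt}|w_1|$ would be constant near it on its leaf. There would then be maximum points with smaller $t$. So the maximum is attained at $t=t_0$, that is,
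$$
|w_1(x,t)|\le e^{-p(t-t_0)}\max_E|w_1(\cdot,t_0)| .
$$
Letting $p\to\infty$ we get $w_1=0$, a contradiction. \ \ $\Box$

\medskip
We now prove (b) and (c). Let $\beta\in V$, and let $F$ be a holomorphic function on $\widetilde D$ with
\begin{equation}\label{eq7}
F\circ\gamma=u_\beta(\gamma)^{-1}F\quad(\gamma\in\pi_1(E)),\qquad |F|\le Cr^{-N}.
\end{equation}
Expand it near $X=0$ as $F=\sum_\alpha F_\alpha(x,\sigma)X^\alpha$. (If $n=2$, there is only the term $\alpha=0$.) For $m=|\alpha|$ define
$$
w_\alpha(x,t):=\sigma^{m/2}F_\alpha(x,\sigma)\,e_{\beta+m\zeta}(x),\qquad \sigma=e^{h(x)+t}.
$$
Here $t\ge t_0$, where $t_0$ is so large that $\phi\le\sigma/4$. By (\ref{eq1}) and (\ref{eq7}),
$$
F_\alpha(\gamma x,\chi(\gamma)\sigma)\,\chi(\gamma)^{m/2}u_\zeta(\gamma)^m=u_\beta(\gamma)^{-1}F_\alpha(x,\sigma).
$$
So $w_\alpha$ descends to $E\times[t_0,\infty)$. Since $\sigma^{m/2}F_\alpha$ is holomorphic and $\bar\partial h=\theta$, we have
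$$
\bar\partial_xw_\alpha=\theta\,\partial_tw_\alpha+(\beta+m\zeta)w_\alpha .
$$
On the ball $|X|^2\le\sigma/4$ we have $r\ge e^{h}/(2\sigma)=e^{-t}/2$. The Cauchy estimates therefore give $|w_\alpha|\le C_\alpha e^{Nt}$.

For (b) take $\beta=0$. By Lemma \ref{le5} and the choice of $\zeta$, the function $w_0$ is constant and $w_\alpha=0$ for $\alpha\ne0$. A holomorphic function of $(x,\sigma)$ that vanishes for all large real $\sigma$ vanishes identically. Hence $F$ is constant.

For (c) let $D'\to D$ be the covering with group $\Gamma':=H_1(E,\Zo)=\Zo^4$, and let $F'$ be a holomorphic $L^2$ function on $D'$. Consider the Fourier series
$$
F_\beta:=\sum_{\gamma\in\Gamma'}u_\beta(\gamma)\,F'\circ\gamma,\qquad \beta\in V/\Lambda .
$$
For each open $O\subset\subset D'$ it converges in $L^2(V/\Lambda)$ with values in the Bergman space of $O$. So for almost every $\beta$ it defines a holomorphic function on $D'$ with $F_\beta\circ\gamma=u_\beta(\gamma)^{-1}F_\beta$. By Plancherel's theorem, with the normalized Haar measure,
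$$
\int_{V/\Lambda}\|F_\beta\|^2_{L^2(D)}\,d\beta=\|F'\|^2_{L^2(D')} .
$$
The submean inequality shows that $F_\beta$ satisfies (\ref{eq7}) for almost every $\beta$. Also, for almost every $\beta$ all the forms $\beta+m\zeta$, $m\ge0$, are admissible and lie outside $\Lambda$. Lemma \ref{le5} then gives $F_\beta=0$. Hence $F'=0$. \ \ $\Box$

\medskip\noindent
{\bf 2.4. Proof of Corollary \ref{c1}.} Let $f$ be a continuous $CR$-function on $bD$. By the Baouendi--Treves theorem [BT] it is locally a uniform limit of holomorphic functions. So its restriction to the boundary of each fibre $D_x$ is $CR$. The fibres are balls of dimension $n-1\ge2$. By the Hartogs--Bochner theorem (see [HL]) these restrictions extend holomorphically into the fibres. The extensions together define a function $F$ on $\overline D$. The maximum principle shows that $F$ is continuous, since the substitution $\sigma\mapsto\sigma-\phi(x)$ identifies nearby closed fibres.

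Fix $x_1\in E$ and a strictly pseudoconvex point of $bD$ over $x_1$. Near this point $f$ extends holomorphically into $D$, by Lewy's theorem. By boundary uniqueness in the fibres the extension equals $F$. So $F$ is holomorphic on an open set meeting $D_{x_1}$.

Let $O\subset\subset D_{x_1}$ be a domain meeting that set, and let $\Delta$ be a sufficiently small coordinate disc about $x_1$, so that $\Delta\times O\subset D$. The integral of $F\,dx$ over any closed contour in $\Delta$ is a holomorphic function on $O$ that vanishes on an open subset. So it vanishes on $O$, and by Morera's theorem $F$ is holomorphic on $\Delta\times O$. Thus $F$ is holomorphic and bounded on $D$. By Theorem \ref{te2}(b) it is constant. \ \ $\Box$

\medskip\noindent
{\bf 2.5. Proof of Theorem \ref{te3}.} Let $R$ be an elliptic curve. Choose points $p,p'\in R$ and line bundles $\mathcal N,\mathcal F$ of degree zero such that
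\begin{equation}\label{eq8}
\Oo(p-p'),\ \mathcal N,\ \mathcal F\quad\mbox{are linearly independent over $\Zo$ in }{\rm Pic}^0(R).
\end{equation}
Give each of the three bundles its flat unitary structure. In flat unitary frames, let $q$ and $s$ be the fibre coordinates of $\mathcal N$ and $\mathcal F$, and let $Z$ be a meromorphic section of $\Oo(p-p')$ with divisor $p-p'$. Each of $q,s,Z$ is locally defined up to a constant factor of modulus one. Fix flat unitary frames near $p$ and $p'$. For a small $c_0>0$, the functions $u=Z$ and $v=1/Z$ are coordinates on disjoint discs $\{|u|<3c_0\}$ about $p$ and $\{|v|<3c_0\}$ about $p'$. Put $\epsilon:=c_0^2$.

Let $Y_0$ be the part of $\{|q|<\epsilon\}\subset\mathcal N$ over the complement of the discs $\{|u|\le c_0\}$ and $\{|v|\le c_0\}$. Let
$$
B:=\{(u,v)\in\Co^2:\ |u|<3c_0,\ |v|<3c_0,\ |uv|<\epsilon\}.
$$
Glue the parts $\{|u|>c_0\}$ and $\{|v|>c_0\}$ of $B$ to $Y_0$, near $p$ and $p'$ respectively, by setting $q=uv$. We obtain a complex surface $Y$ on which $|q|:Y\to[0,\epsilon)$ is proper. The curve $\{q=0\}$ is $R$ with $p$ and $p'$ identified. The chosen frames extend the pullback of $\mathcal F$ to a flat unitary bundle on $Y$ that is trivial over $B$. We denote it again by $\mathcal F$.

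The open set $Y':=\{|q|<3\epsilon/4\}$ is K\"ahler. Indeed, take a smooth form $\omega_0\ge0$ on $R$ vanishing exactly on the two removed discs, pull it back to $Y_0$ and extend it by zero. Then $\omega_0+dd^c|q|^2$ is nonnegative on $Y$ and positive on $Y_0$. Let $\vartheta$ be a smooth function on $B$ equal to $1$ where $\max(|u|,|v|)\le2c_0$ and to $0$ where $\max(|u|,|v|)\ge5c_0/2$. Adding a small positive multiple of $dd^c(\vartheta(|u|^2+|v|^2))$ makes the form positive on $\overline{Y'}$.

Let $\widetilde Y\to Y$ be the infinite cyclic covering formed from copies $Y_j$ of $Y_0$ and $B_j$ of $B$, $j\in\Zo$. The $u$-side of $B_j$ is glued to $Y_j$ and the $v$-side to $Y_{j+1}$. Let $\tau$ be the shift $j\mapsto j+1$. The curve $\{q=0\}\subset\widetilde Y$ is a chain of copies $R_j$ of $R$, with $p\in R_j$ identified with $p'\in R_{j+1}$. In $B_j$ we have $R_j=\{v=0\}$ and $R_{j+1}=\{u=0\}$. Define
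$$
z:=q^jZ\quad\mbox{on }Y_j,\qquad z:=u^{j+1}v^j\quad\mbox{on }B_j .
$$
These formulas agree on the overlaps. So $z$ is a meromorphic function on $\widetilde Y$, locally defined up to a constant factor of modulus one, with divisor $\sum_j jR_j$. It has no points of indeterminacy, so $|z|:\widetilde Y\to[0,\infty]$ is continuous.

The function $\Psi:=|z|^2+4|q|^2/\epsilon^2$ vanishes on the half-chain $\bigcup_{j\ge1}R_j$. Let $c\in(0,1)$ be a regular value of $\Psi$, and let $W$ be the component of $\{\Psi<c\}$ containing this half-chain. On the pullback of $\mathcal F$ to $\widetilde Y$, put
$$
\Phi:=\Psi+(\log|s|)^2,\qquad \widetilde D:=\{(y,s):\ y\in W,\ \Phi(y,s)<c\}.
$$
Then $\widetilde D$ is a domain with annuli as fibres over $W$. Its boundary is smooth and real analytic, and $|q|\le\epsilon/2$ and $|\log|s||\le1$ on its closure. The function $\Phi$ is plurisubharmonic near this closure. It is strictly plurisubharmonic outside the complex hypersurface $\{dz\wedge dq=0\}$. A real hypersurface meets a complex hypersurface in a nowhere dense subset, so the strictly pseudoconvex points are dense in $b\widetilde D$.

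Complete the fibres of $\mathcal F$ to projective lines and take the quotient by
$$
(y,s)\mapsto(\tau y,e^3s).
$$
The result is the projectivization of a vector bundle of rank two on $Y$. Let $M$ be its part over $Y'$. It is K\"ahler, since the K\"ahler form above is positive on the compact set $\overline{Y'}$. Let $H\subset M$ be the union of the two sections $s=0$ and $s=\infty$.

The translates of the closure of $\widetilde D$ lie in the disjoint closed shells $|\log|s|-3j|\le1$. So this closure is mapped injectively and properly into $M\setminus H$. Let $D\cong\widetilde D$ be the image of $\widetilde D$. Then $D\subset\subset M$, and $bD\setminus H$ is the image of $b\widetilde D$. In particular $D$ is locally Stein at the points outside $H$.

Let $O$ be a small coordinate ball about a point of $bD\cap H$. Then $D\cap O$ is a locally Stein open subset of the Stein domain $O\setminus H$, so it is Stein by Oka's theorem. Moreover, the connected set $O\setminus H$ meets both $D$ and the images of the gaps between the shells. So it meets $bD$, and $bD\setminus H$ is dense in $bD$. This proves that $D$ is locally Stein, and gives (a) and (b). Statement (c) rests on the following lemma.

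\begin{Lm}\label{le6}
Every holomorphic section of $\mathcal F^{-k}$ over $W$ is zero if $k\ne0$, and constant if $k=0$.
\end{Lm}
{\bf Proof.} Let $F$ be such a section. If $k=0$, then $F$ is constant on the connected union of the compact curves $R_j$, $j\ge1$, and we subtract this constant. Suppose that $F\not\equiv0$. Let $m_j\ge0$ be its order of vanishing along $R_j$, $j\ge1$, and put $b_j:=m_{j+1}-m_j$.

For $j\ge2$, the restriction $F_j$ of $F/q^{m_j}$ to $R_j$ is a nonzero meromorphic section of $\mathcal F^{-k}\otimes\mathcal N^{-m_j}$, holomorphic outside $p$ and $p'$. Near the node in $B_j$ the section $F$ is divisible by $u^{m_{j+1}}v^{m_j}$, and $q=uv$. So $F_j$ has order at least $b_j$ at $p$. In the same way it has order at least $-b_{j-1}$ at $p'$. Thus
\begin{equation}\label{eq9}
{\rm div}\,F_j\ge b_j\,p-b_{j-1}\,p' .
\end{equation}
The left side has degree zero, so $b_j\le b_{j-1}$. Since all $m_j$ are nonnegative, the nonincreasing sequence of integers $b_j$ is nonnegative. It therefore equals a constant $b$ for large $j$.

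For such $j$ both sides of (\ref{eq9}) have degree zero, so they are equal. Hence $\mathcal F^{-k}\otimes\mathcal N^{-m_j}\cong\Oo(p-p')^{b}$, and (\ref{eq8}) gives $k=m_j=b=0$. But for $k=0$ we arranged that $m_j\ge1$. This contradiction proves the lemma. \ \ $\Box$

\medskip
A holomorphic function on $\widetilde D$ has a Laurent expansion $\sum_{k\in\Zo}F_ks^k$ along the fibres. The coefficient $F_k$ is a holomorphic section of $\mathcal F^{-k}$ over $W$. By Lemma \ref{le6} the function is constant. \ \ $\Box$

\section{Concluding Remarks.}
The domains treated in [Br1] lie in a covering of a Stein manifold and have relatively compact projection. The domain $W$ of Section 2.5 is of the same kind, except that the base is a K\"ahler surface containing a nodal curve. Its boundary is smooth, real analytic, pseudoconvex, and strictly pseudoconvex on a dense open set. By Lemma \ref{le6} it has no nonconstant holomorphic functions. Thus strict pseudoconvexity on a dense open subset of the boundary does not replace the Stein hypothesis of [Br1] as a source of holomorphic functions.

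The smoothly bounded domains of Theorems \ref{te1} and \ref{te2} are built from a flat half-plane bundle whose holonomy dilates the normal direction to the boundary. Such holonomy cannot occur along a compact curve in the boundary of a domain with a global plurisubharmonic defining function. That is the setting of the disc bundles in the Grauert--Riemenschneider conjecture, and our examples do not decide it.

\medskip\noindent
{\bf Problem.} {\em Let $D=\{\rho<0\}$ be a relatively compact domain in a K\"ahler manifold, where $\rho$ is smooth and plurisubharmonic near $\overline D$ and $d\rho\ne0$ on $bD$. Suppose that $bD$ is strictly pseudoconvex at one point. Does every covering of $D$ carry an infinite-dimensional space of holomorphic $L^2$ functions?}

\end{document}
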